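\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rad}{rad}

\title[Singular Sets for Dini-Coefficient Surface Energies]{Parametrization of the Singular Set of Almost-Minimizers of Dini-Coefficient Surface Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider almost-minimizers in $\R^n$ of the surface energy with integrand $\langle A(x)\nu,\nu\rangle^{1/2}$. If the coefficients and the error in minimality are controlled by a Dini modulus, we prove that the whole singular set lies locally in a single Lipschitz image of an $(n-8)$-dimensional cube. In $\R^9$ it lies locally in boundedly many bi-Lipschitz curves. The Dini condition is sharp: for every modulus which violates it and every $n\ge9$, there is an exact minimizer whose singular set is not rectifiable and has locally infinite $(n-8)$-dimensional measure.
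\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of the Plateau problem need not be smooth. An area-minimizing boundary in $\R^n$ can have singular points as soon as $n\ge8$, and a basic task is to describe the set which they form. The same question arises when area is replaced by an energy depending on position and direction. In that case one also wants to know how much regularity of the energy is needed.

We address both questions for the energies
\[
\cF_A(E;U)=\int_{U\cap\partial^*E}\langle A(x)\nu_E,\nu_E\rangle^{1/2}\,d\cH^{n-1},
\]
where $E$ is a set of locally finite perimeter. By a \textbf{modulus} we mean a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. It is \textbf{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. We assume that $A$ is symmetric and that, for constants $0<\lambda\le\Lambda$,
\begin{equation}\label{coeff}
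\lambda I\le A(x)\le\Lambda I,\qquad \|A(x)-A(y)\|\le\omega(|x-y|).
\end{equation}
We call $E$ an \textbf{$\omega$-almost-minimizer} of $\cF_A$ in the open set $U$ at scale $R_0\in(0,\infty)$ if $\partial E=\overline{\partial^*E}$ and
\begin{equation}\label{almost}
\cF_A(E;B(x,r))\le\cF_A(F;B(x,r))+\omega(r)\,r^{n-1}
\end{equation}
whenever $x\in U$, $r<R_0$ and $E\Delta F\Subset U\cap B(x,r)$. A \textbf{blow-up} of $E$ at $x$ is a local $L^1$ limit of $(E-x)/r$ along a sequence of radii tending to zero. The \textbf{singular set} $\Sigma(E;U)$ consists of the points of $U\cap\partial E$ at which no blow-up is a half-space.

Simmons \cite{Simmons} studied the H\"older case $\omega(r)=\kappa r^\alpha$, $0<\alpha<1$, in which $\Sigma(E;U)=U\cap(\partial E\setminus\partial^*E)$ (see Lemma \ref{blowups}). His main theorem says that $U\cap\partial^*E$ is a $C^{1,\alpha/4}$-hypersurface, and that the singular set is empty for $n\le7$, discrete for $n=8$, and of Hausdorff dimension at most $n-8$ for $n\ge9$. We replace the dimension estimate by a parametrization, and the H\"older condition by the Dini condition.

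\begin{theorem}[Structure of the singular set]\label{main}
Let $n\ge2$, let $\omega$ be a Dini modulus, and let $A$ satisfy \eqref{coeff}. There is $L=L(n,\lambda,\Lambda,\omega,R_0)$ with the following property. If $E$ is an $\omega$-almost-minimizer of $\cF_A$ in $U$ at scale $R_0$, then $\Sigma=\Sigma(E;U)$ is relatively closed in $U$, and whenever $B(x_0,2r)\subset U$ and $r\le R_0$:
\begin{enumerate}
\item[(i)] if $n\le7$, then $\Sigma$ is empty;
\item[(ii)] if $n=8$, then $\Sigma\cap B(x_0,r)$ has at most $L$ points;
\item[(iii)] if $n\ge9$, then $\Sigma\cap B(x_0,r)$ is contained in the image of one $L$-Lipschitz map $[0,r]^{n-8}\to\R^n$;
\item[(iv)] if $n=9$, then $\Sigma\cap B(x_0,r)$ is contained in the union of at most $L$ curves, each of which is an $L$-bi-Lipschitz image of $\R$.
\end{enumerate}
\end{theorem}

No null set is discarded in (iii) or (iv). Writing $I_s(K)$ for the open $s$-neighborhood of $K$, we obtain the following consequence.

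\begin{corollary}[Minkowski content]\label{mink}
In the setting of Theorem \ref{main}, with $n\ge8$, we have $|I_s(\Sigma\cap B(x_0,r))|\le Cs^8r^{n-8}$ for $0<s\le r$, where $C=C(n,L)$. Moreover, every compact $K\subset\Sigma$ satisfies
\[
\lim_{s\to0^+}\frac{|I_s(K)|}{(\pi^4/24)\,s^8}=\cH^{n-8}(K)<\infty .
\]
\end{corollary}

Our second theorem shows that the Dini condition is necessary, even for rectifiability in the usual sense and even for exact minimizers. It also shows that Lipschitz images cannot be replaced by Lipschitz graphs in Theorem \ref{main}.

\begin{theorem}[Sharpness]\label{sharp}
Let $n\ge9$ and let $\omega$ be a modulus with $\int_0^1\sqrt{\omega(r)}\,dr/r=\infty$. There are a function $a\colon\R^n\to[1,2]$ such that $A=a^2I$ satisfies \eqref{coeff}, and a minimizer $E$ of $\cF_A$ in $\R^n$, whose singular set $\Sigma$ has the following properties:
\begin{enumerate}
\item[(i)] $\Sigma$ is not contained in a countable union of Lipschitz graphs over $(n-8)$-planes;
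\item[(ii)] if $\omega$ is not Dini, then for every open ball $B$ meeting $\Sigma$, the set $\Sigma\cap B$ has infinite $\cH^{n-8}$-measure and is not countably $\cH^{n-8}$-rectifiable.
\end{enumerate}
\end{theorem}

Every modulus which is not Dini satisfies the hypothesis of Theorem \ref{sharp}.

For minimizers of perimeter, the bound $n-8$ on the dimension of the singular set goes back to Simons \cite{Simons} and Federer \cite{Fed70}. Simon \cite{Si95} proved that this set is rectifiable. Building on the quantitative stratification of Cheeger and Naber \cite{CN}, Naber and Valtorta \cite{NV} proved the upper bound in Corollary \ref{mink} for minimizers in Riemannian manifolds of bounded geometry. They also proved that all singular strata of an integral varifold of bounded mean curvature are rectifiable. Rectifiability in these results allows an exceptional null set. Recently Huang and Zhao \cite{HZ} covered the points having a tangent cone $C_{3,3}\times\R^k$ or $C_{2,4}\times\R^k$ by countably many $C^1$ graphs, with no exceptional set. Theorem \ref{main} makes no assumption on the tangent cones. To our knowledge, (iii) and (iv) are new even for minimizers of perimeter.

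Almost-minimizers satisfy no Euler--Lagrange equation. For perimeter, their regularity theory is due to Tamanini \cite{Tam}, and Focardi, Marchese and Spadaro \cite{FMS} showed that $n-8$ also bounds the Minkowski dimension of their singular sets. At regular points the natural exponent in the H\"older case is $\alpha/2$; see \cite{Tam,DuS}. For completeness we derive it from Simmons' theorem in Appendix \ref{app}, by a standard argument. As for examples, Simon \cite{Si23} produced stable minimal hypersurfaces in smooth metrics whose singular sets are arbitrary closed subsets of a plane; see also \cite{Liu}. Those singular sets are of course rectifiable.

Our proof borrows two schemes. The dichotomy between thick and thin balls and the induction on the drop of a monotone quantity come from \cite{NV}. The composition of averaged projections, whose distortion is quadratic in the angles, comes from the work of Toro \cite{Toro} and David and Toro \cite{DT} on Reifenberg's theorem. In \cite{NV} the approximating planes are controlled by averages over the singular set, which leads to integral bounds on the distortion. We instead attach a canonical plane to every point and scale, and in each ball we use the plane of the point at which $E$ is closest to being a cone. The angles seen from a point $x$ are then controlled by the monotonicity formula at $x$ itself, and the distortion is bounded pointwise. We do not know whether finitely many bi-Lipschitz images suffice when $n\ge10$.

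The paper is organized as follows. Section \ref{prelim} fixes notation and lists the results we quote. Section \ref{basic} extracts from almost-minimality the three estimates that we need. In Section \ref{charts} we construct bi-Lipschitz charts, which we assemble into a Lipschitz parametrization in Section \ref{lip} and into bi-Lipschitz curves in Section \ref{curves}. We prove Theorem \ref{main} in Section \ref{analysis} and Theorem \ref{sharp} in Section \ref{examples}.

\section{Preliminaries}\label{prelim}

Our notation for sets of finite perimeter is that of \cite{Maggi}. In particular, $\mu_E=\nu_E|\mu_E|$ is the Gauss--Green measure and $P(E;\cdot)=|\mu_E|$. Balls are open, $B_r=B(0,r)$, and $r_j=2^{-j}$ for integers $j\ge0$. A modulus is subadditive and satisfies $\omega(tr)\le\max\{1,t\}\,\omega(r)$. Besides the basic theory in \cite{Fed,Maggi}, we use the following results.

\begin{enumerate}
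\item[(K1)] A perimeter-minimizing cone with nonzero perimeter is a half-space if $n\le7$ \cite{Simons}. In any dimension, it is a half-space or its density at the vertex is at least a constant $c(n)>1$ \cite{All}. A minimizer which is invariant along a subspace is a cylinder over a minimizer \cite[Chapter 28]{Maggi}.
\item[(K2)] If a closed set is a Lipschitz image of a bounded subset of $\R^k$, then its $k$-dimensional Minkowski content exists and equals its $\cH^k$-measure \cite[3.2.39]{Fed}.
\item[(K3)] For $n\ge3$, an $L$-bi-Lipschitz map from a compact subset of $\R$ into $\R^n$ extends to a $C(n,L)$-bi-Lipschitz map from $\R$ into $\R^n$ \cite[Section 17]{DS}.
\item[(K4)] If $\sum\beta_j\cos(2^jt)$ converges on a set of positive measure, then $\sum\beta_j^2<\infty$ \cite[Chapter V, Section 6]{Zyg}.
\end{enumerate}

\section{Basic Properties of Almost-Minimizers}\label{basic}

In this section $E$, $A$ and $\omega$ are as in Theorem \ref{main}, and constants depend only on $n,\lambda,\Lambda,\omega,R_0$. For $x\in U$ we put
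\[
R_x=\min\{R_0,\dist(x,\partial U)\},\qquad E^x=A(x)^{-1/2}(E-x).
\]

\subsection{The almost-monotonicity formula}

Comparing $E$ with the set obtained by removing a ball gives
\begin{equation}\label{upper}
P(E;B(x,r))\le Cr^{n-1}\qquad\text{for }r<R_x.
\end{equation}
As in \cite[Section 4]{Simmons}, freezing the coefficients gives
\begin{equation}\label{frozen}
P(E^x;B_s)\le P(F;B_s)+C\omega(s)s^{n-1}
\quad\text{if }F\Delta E^x\Subset B_s,\ s<\Lambda^{-1/2}R_x.
\end{equation}
Indeed, we may assume $P(F;B_s)\le P(E^x;B_s)\le Cs^{n-1}$. The affine change of variable turns $\cF_{A(x)}$ into $\det A(x)^{1/2}$ times perimeter, and on $B(x,\Lambda^{1/2}s)$ the integrands of $\cF_A$ and $\cF_{A(x)}$ differ by at most $C\omega(s)$. Thus \eqref{frozen} follows from \eqref{almost}.

We work with the weighted density ratio
\[
\Theta(G,r)=r^{1-n}\int_{B_r}\Big(1-\frac{|z|^2}{r^2}\Big)\,d|\mu_G|(z),
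\]
which is locally Lipschitz in $r$.

\begin{lemma}[Almost-monotonicity]\label{mono}
Let $x\in U$ and $G=E^x$. For a.e.\ $r<\Lambda^{-1/2}R_x$,
\[
\frac{d}{dr}\Theta(G,r)\ge r^{-n-2}\int_{B_r}(z\cdot\nu_G)^2\,d|\mu_G|-C\frac{\omega(r)}r .
\]
\end{lemma}

\begin{proof}
We use the classical comparison with cones. By slicing \cite[4.3]{Fed}, for a.e.\ $s$ the trace of $G$ on $\partial B_s$ has perimeter $\cH^{n-2}(\partial^*G\cap\partial B_s)$ in the sphere. Replace $G$ in $B_s$ by the cone over this trace, and apply \eqref{frozen} in slightly larger balls. We obtain
\[
P(G;B_s)\le\frac{s}{n-1}\cH^{n-2}(\partial^*G\cap\partial B_s)+C\omega(s)s^{n-1}.
\]
Multiply by $2(n-1)s$ and integrate over $(0,r)$. The coarea formula on $\partial^*G$ and the inequality $\sqrt{1-t}\le1-t/2$ give
\[
(n-1)\int_{B_r}(r^2-|z|^2)\,d|\mu_G|\le\int_{B_r}\big(2|z|^2-(z\cdot\nu_G)^2\big)\,d|\mu_G|+C\omega(r)r^{n+1}.
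\]
This is the assertion, because
\[
r^{n+2}\frac d{dr}\Theta(G,r)=\int_{B_r}\big((n+1)|z|^2-(n-1)r^2\big)\,d|\mu_G|.\qedhere
\]
\end{proof}

Since $\omega$ is Dini, the limit $\theta(x)=\lim_{r\to0^+}\Theta(E^x,r)$ exists, and
\begin{equation}\label{dens}
\theta(x)\le\Theta(E^x,r)+C\int_0^r\omega(s)\,\frac{ds}s .
\end{equation}
For fixed $r$ the right-hand side is continuous in $x$, so $\theta$ is upper semicontinuous.

\subsection{Compactness and blow-ups}

\begin{lemma}[Compactness]\label{compact}
Let $E_h$ be $\omega$-almost-minimizers of $\cF_{A_h}$ in $U_h$, all with the same $\lambda,\Lambda,\omega,R_0$. Let $x_h\in U_h$ and $s_h/R_{x_h}\to0^+$. Then a subsequence of $G_h=E_h^{x_h}/s_h$ converges locally to a perimeter minimizer $G$ in $\R^n$, and $|\mu_{G_h}|\to|\mu_G|$ weakly.
\end{lemma}

\begin{proof}
By \eqref{upper}, a subsequence converges locally to a set $G$. We may also assume that the traces on $\partial B_s$ converge in $L^1$ for a.e.\ $s$. For almost every $s$ and every $F$ with $F\Delta G\Subset B_s$, comparison of $G_h$ with $(F\cap B_s)\cup(G_h\setminus B_s)$ by means of \eqref{frozen} gives $\limsup P(G_h;B_s)\le P(F;B_s)$. By lower semicontinuity $G$ is a minimizer. The choice $F=G$ gives the convergence of the perimeters.
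\end{proof}

Let $\theta_0$ be the value of $\Theta$ for a half-space with $0$ on its boundary.

\begin{lemma}[Blow-ups]\label{blowups}
There is $\gamma=\gamma(n)>0$ such that
\[
\Sigma(E;U)=\{x\in U\cap\partial E:\theta(x)\ge\theta_0+\gamma\}.
\]
This set is relatively closed, and it is empty for $n\le7$. All blow-ups of $E$ at points of $U$ are cones. In the H\"older case, $\Sigma(E;U)=U\cap(\partial E\setminus\partial^*E)$.
\end{lemma}

\begin{proof}
We have $\theta=\theta_0$ on $U\cap\partial^*E$, and hence $\theta\ge\theta_0$ on $U\cap\partial E$. A blow-up $G$ of $E^x$ at $0$ is a minimizer with $\Theta(G,\cdot)\equiv\theta(x)$. Lemma \ref{mono} with $\omega=0$ gives $z\cdot\nu_G=0$, so $G$ is a cone. All assertions but the last now follow from (K1) and the upper semicontinuity of $\theta$.

At points of $\partial^*E$ the blow-up is a half-space. Conversely, if a blow-up of $E^x$ is a half-space, then the excess of $E^x$ tends to zero along the same radii, because the perimeters converge. In the H\"older case, \cite[Proposition 5.1 and Theorem 9.2]{Simmons} state that the excesses of $E^x$ and $E$ are comparable, and that small excess at a small scale makes $\partial E$ a $C^{1,\alpha/4}$ graph near $x$. Thus $x\in\partial^*E$.
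\end{proof}

\subsection{Approximate symmetries}

We measure the failure of $E$ to be a cone with vertex $x$ by
\[
d(x,r)=r^{-n}\int_{B(x,r)}|(z-x)\cdot\nu_E|\,d|\mu_E|(z).
\]
To measure translation invariance, fix functions $\psi_l\in C_c^\infty(B_1)$, $l\ge1$, whose span is uniformly dense in $C_c(B_1)$ and which satisfy $\sum_l(\|\psi_l\|_\infty+\|\nabla\psi_l\|_\infty)^2\le1$. Define a linear map $T_{x,r}\colon\R^n\to\ell^2$ by
\begin{equation}\label{Tdef}
(T_{x,r}e)_l=r^{1-n}\int\psi_l\Big(\frac{z-x}r\Big)\,e\cdot\nu_E\,d|\mu_E|
=r^{-n}\int_E(\partial_e\psi_l)\Big(\frac{z-x}r\Big)\,dz .
\end{equation}
Let $\sigma_1(x,r)\le\dots\le\sigma_n(x,r)$ be its singular values. Both $d$ and $T$ are invariant under rescaling, and $T$ is continuous under local convergence of sets. Moreover, $T_{x,r}e=0$ if and only if $\partial_e1_E=0$ in $B(x,r)$, and
\begin{equation}\label{Tbound}
|T_{x,r}e|\le r^{1-n}\int_{B(x,r)}|e\cdot\nu_E|\,d|\mu_E| .
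\end{equation}

\begin{proposition}[Square function and nondegeneracy]\label{input}
There are constants $\vartheta\in(0,1)$ and $C$ such that
\[
\int_0^{\vartheta R_x}d(x,r)^2\,\frac{dr}r\le C\qquad\text{for all }x\in U.
\]
If $n\ge8$, then also $\sigma_{n-7}(x,r)\ge1/C$ for all $x\in\Sigma(E;U)$ and $r\le\vartheta R_x$.
\end{proposition}

\begin{proof}
The affine change of variable carries the measure $(z-x)\cdot\mu_E$ to $\det A(x)^{1/2}$ times $z\cdot\mu_{E^x}$. With $s=\lambda^{-1/2}r$, the Cauchy--Schwarz inequality and \eqref{upper} therefore give
\[
d(x,r)^2\le Cs^{-n-1}\int_{B_s}(z\cdot\nu_{E^x})^2\,d|\mu_{E^x}| .
\]
The first assertion follows by integrating Lemma \ref{mono}.

If the second fails, there is a sequence as in Lemma \ref{compact} with $x_h$ singular and $\sigma_{n-7}(x_h,s_h)\to0$. By \eqref{dens}, the limit $G$ satisfies $\Theta(G,\cdot)\ge\theta_0+\gamma$. We may assume $A_h(x_h)\to A_\infty$. The map $T_{0,1}$ of the set $A_\infty^{1/2}G$ then has a kernel of dimension at least $n-7$. Hence $G$ is invariant along an $(n-7)$-dimensional subspace near the origin. A blow-up of $G$ at $0$ is thus a cylinder over a minimizing cone in $\R^7$, and it has $\Theta\ge\theta_0+\gamma$. This contradicts (K1).
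\end{proof}

\section{Approximate Spines and the Chart Theorem}\label{charts}

In the next three sections minimality plays no further role. We keep only the following properties.

\begin{definition}[Admissible pairs]
Let $0\le k\le n-1$ and $M\ge1$. Let $E$ be a set of locally finite perimeter and let $S\subset\R^n$ have diameter less than $1$. Put
\[
W_j(x)=\sum_{i\ge j}d(x,64r_i)^2 .
\]
The pair $(E,S)$ is \textbf{$(k,M)$-admissible} if, for all $x\in S$ and $0<r\le64$,
\[
P(E;B(x,r))\le Mr^{n-1},\qquad \sigma_{k+1}(x,r)\ge1/M,\qquad W_0(x)\le M .
\]
\end{definition}

If $S'\subset S$ has diameter less than $r_j$, then dilating $(E,S')$ by $2^j$ produces a $(k,M)$-admissible pair, whose function $W_0$ is the old $W_j$.

Fix an admissible pair with $k\ge1$. In this section constants depend only on $n$ and $M$ unless we say otherwise.

\subsection{Approximate spines}

\begin{lemma}[Dependence on center and scale]\label{Tlip}
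If $|x-y|\le5r$, then
\begin{align*}
r^{-1}|T_{x,r}(y-x)|+\|T_{x,r}-T_{y,r}\|&\le C\big(d(x,8r)+d(y,8r)\big),\\
\|T_{x,r}-T_{x,r/2}\|&\le Cd(x,8r).
\end{align*}
\end{lemma}

\begin{proof}
Let $e$ be a unit vector, $v=y-x$, and $g=(\partial_e\psi_l)((z-x)/r)$. Differentiating the last expression in \eqref{Tdef} and using the Gauss--Green formula, we find
\begin{align*}
v\cdot\nabla_x(T_{x,r}e)_l&=-r^{-n}\int g\;v\cdot\nu_E\,d|\mu_E|,\\
r\,\partial_r(T_{x,r}e)_l&=-r^{-n}\int g\;(z-x)\cdot\nu_E\,d|\mu_E| .
\end{align*}
Integrating the second identity from $r/2$ to $r$ gives the second estimate. For the first estimate, note that
\[
|v\cdot\nu_E|\le|(z-x)\cdot\nu_E|+|(z-y)\cdot\nu_E|,
\]
and that balls of radius $r$ centered on $[x,y]$ lie in $B(x,8r)\cap B(y,8r)$. Now use \eqref{Tbound}, and integrate the first identity along $[x,y]$.
\end{proof}

Suppose $x\in S$ and $\sigma_k(x,r_j)\le1/(2M)$. We then let $\Pi_j^x$ be the orthogonal projection onto the span of the first $k$ eigenvectors of $Q=T_{x,r_j}^*T_{x,r_j}$, and we put
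\[
\pi_j^x(z)=x+\Pi_j^x(z-x),\qquad \eps_j(x)=d(x,8r_j).
\]
The image of $\pi_j^x$ is the \textbf{approximate spine} at $(x,j)$.

The spectral gap makes this projection a Lipschitz function of $Q$. Indeed, take two such pairs $(Q,\Pi)$ and $(Q',\Pi')$, and let $H=(I-\Pi')\Pi$. Then $Q'H-HQ=(I-\Pi')(Q'-Q)\Pi$, while $\|Q'H\|\ge M^{-2}\|H\|$ and $\|HQ\|\le(2M)^{-2}\|H\|$. By symmetry, $\|\Pi-\Pi'\|\le C\|Q-Q'\|$. We also have $\|T_{x,r_j}\|\le M$ and $|(I-\Pi_j^x)v|\le M|T_{x,r_j}v|$. Whenever the projections are defined, Lemma \ref{Tlip} therefore yields
\begin{align}
\|\Pi_j^x-\Pi_j^y\|+r_j^{-1}|y-\pi_j^x(y)|&\le C\big(\eps_j(x)+\eps_j(y)\big)\quad\text{if }|x-y|\le5r_j,\label{across}\\
\|\Pi_j^x-\Pi_{j+1}^x\|&\le C\eps_j(x).\label{down}
\end{align}

\subsection{Thick and thin scales}

Given an integer $p\ge1$ and $\eta\in(0,1)$, define the decreasing sequence of sets
\[
Y_j=\{y\in S: W_0(y)-W_{j+p}(y)\le\eta\},\qquad j\ge0 .
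\]
For $x\in S$, we call $(x,j)$ \textbf{thin} if $Y_j\cap B(x,50r_j)$ lies in the open $r_{j+p}$-neighborhood of an affine $(k-1)$-plane. Otherwise we call it \textbf{thick}. The next lemma does not require $x$ to belong to $Y_j$.

\begin{lemma}[Thick scales]\label{thick}
Given $p$ and $\delta>0$, there is $\eta=\eta(n,M,p,\delta)$ such that every thick pair $(x,j)$ satisfies
\[
\sigma_k(x,r_j)\le\frac1{2M},\qquad\sum_{i=0}^j\eps_i(x)^2\le\delta^2 .
\]
\end{lemma}

\begin{proof}
Here constants may also depend on $p$. Write $r=r_j$. Choose $y_0,\dots,y_k\in Y_j\cap B(x,50r)$, each at distance at least $2^{-p}r$ from the affine span of its predecessors. Let $V$ be their affine span.

A unit vector parallel to $V$ is a combination of the vectors $y_l-y_0$ with coefficients bounded by $C/r$. Since $y_l-y_0=(z-y_0)-(z-y_l)$, estimate \eqref{Tbound} gives $|T_{x,r}(y_l-y_0)|\le Cr\sqrt\eta$. Hence $\sigma_k(x,r)\le C\sqrt\eta$.

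Let $x'$ be the projection of $x$ onto $V$, and let $h=|x-x'|\le50r$. We have $x'=\sum a_ly_l$ with $\sum a_l=1$ and $|a_l|\le C$. For $y\in B(x,50r)$ and $s\le r$, estimate \eqref{Tbound} and the identity $x-y=(z-y)-(z-x)$ give
\begin{equation}\label{small}
|T_{x,s}(x-y)|\le C\big(s^{1-n}r^n\,d(y,64r)+s\big).
\end{equation}
Take $s=\eta^{1/(2n)}r$, so that $|T_{x,s}(x-y_l)|\le Cs$. If $h>0$, the vectors $x-y_l$ span a space of dimension $k+1$, and its unit vectors are combinations of them with coefficients bounded by $C/h$. Thus $1/M\le\sigma_{k+1}(x,s)\le Cs/h$. In all cases $h\le C\eta^{1/(2n)}r$.

Finally, $z-x=\sum a_l(z-y_l)-(x-x')$, and $B(x,8r_i)\subset B(y_l,64r_i)$ for $i\le j$. Therefore
\[
\eps_i(x)\le C\sum_{l=0}^kd(y_l,64r_i)+C\frac h{r_i}\qquad(0\le i\le j).
\]
The sum of the squares is at most $C\eta+C\eta^{1/n}$.
\end{proof}

\subsection{Construction of charts}

\begin{theorem}[Chart theorem]\label{chart}
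For every $p$ there is $\eta=\eta(n,M,p)$ with the following property. Let $a\ge0$ be an integer and let $X\subset S$ be finite, with $\diam X<r_a$. Suppose that $(x,j)$ is thick whenever $x\in X$, $j\ge a$, and $B(x,r_j)$ contains another point of $X$. Then there is $\iota\colon X\to\R^k$ such that
\[
|x-y|\le|\iota(x)-\iota(y)|\le2|x-y|\qquad\text{for all }x,y\in X .
\]
\end{theorem}

\begin{proof}
We shall choose $\delta=\delta(n,M)$ small, and we take $\eta$ from Lemma \ref{thick}. Assume $\#X\ge2$. Let $J(x)\ge a$ be the largest $j$ for which $B(x,r_j)$ contains another point of $X$, and let $X_j=\{x\in X:J(x)\ge j\}$. Then $\Pi_j^x$ is defined for $a\le j\le J(x)$, and
\begin{equation}\label{budget}
\sum_{j=a}^{J(x)}\eps_j(x)^2\le\delta^2 .
\end{equation}

\emph{Step 1: averaged projections.} Fix $j\ge a$. Take a smooth partition of unity $\{\varphi_\beta\}$ on $\R^n$ whose supports have diameter at most $r_j$, with $\sum|\nabla\varphi_\beta|\le C/r_j$. Among the points of $X_j$ at distance less than $2r_j$ from $\spt\varphi_\beta$, if there are any, choose a point $x_\beta$ which \emph{minimizes} $\eps_j$. Write $\pi_\beta=\pi_j^{x_\beta}$ and $\Pi_\beta=\Pi_j^{x_\beta}$, and set
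\[
\Phi_j=\sum_\beta\varphi_\beta\pi_\beta\qquad\text{on }I_{2r_j}(X_j).
\]
Let $x\in X_j$ and $z\in B(x,2r_j)$, and abbreviate $\pi_j^x,\Pi_j^x,\eps_j(x)$ to $\pi,\Pi,\eps$. We claim that
\begin{gather}
|\Phi_j(z)-\pi(z)|\le C\eps r_j,\qquad\|D\Phi_j(z)-\Pi\|\le C\eps,\label{first}\\
\|\Pi\,D\Phi_j(z)\,\Pi-\Pi\|\le C\eps\big(\eps+r_j^{-1}|z-\pi(z)|\big).\label{second}
\end{gather}
If $z\in\spt\varphi_\beta$, then $|x_\beta-x|\le5r_j$, and $\eps_j(x_\beta)\le\eps$ by the choice of $x_\beta$. So \eqref{across} gives $\|\Pi_\beta-\Pi\|\le C\eps$ and $|\pi_\beta(z)-\pi(z)|\le C\eps r_j$. This proves \eqref{first}, because
\[
D\Phi_j=\sum\varphi_\beta\Pi_\beta+\sum(\pi_\beta-\pi)\otimes\nabla\varphi_\beta .
\]
Next, $\|\Pi\Pi_\beta\Pi-\Pi\|=\|(I-\Pi_\beta)\Pi\|^2\le C\eps^2$ and
\[
\Pi\big(\pi_\beta(z)-\pi(z)\big)=(\Pi-\Pi_\beta)\big(\pi_\beta(z)-z\big).
\]
These two facts prove \eqref{second}.

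\emph{Step 2: orbits.} For $x\in X$ put $x^{J(x)+1}=x$, and let $x^j=\Phi_j(x^{j+1})$ for $j=J(x),\dots,a$. By \eqref{first}, $|x^j-x|\le|x^{j+1}-x|+C\delta r_j$. So for small $\delta$ the orbit is well defined, and
\begin{equation}\label{orbit}
|x^j-x|\le C\delta r_j .
\end{equation}

\emph{Step 3: distortion.} Fix distinct $x,y\in X$, and let $r_{b+1}\le|x-y|<r_b$. Then $a\le b\le\min\{J(x),J(y)\}$. Write $v_j=y^j-x^j$, $\Pi_j=\Pi_j^x$ and $\eps_j=\eps_j(x)$. For $a\le j\le b$ the segment $[x^{j+1},y^{j+1}]$ lies in $B(x,2r_j)$. Thus, by \eqref{first}, both $x^j$ and $y^j$ lie within $C\eps_jr_j$ of the approximate spine at $(x,j)$. By \eqref{orbit}, $|v_b|=(1+O(\delta))|x-y|$. Hence the inequality
\begin{equation}\label{tangent}
|(I-\Pi_j)v_j|\le C_1\eps_j|v_j|
\end{equation}
holds for $j=b$, if $C_1=C_1(n,M)$ is large.

Suppose that it holds for $j+1$, where $a\le j<b$, and put $e=\eps_j+\eps_{j+1}$. By \eqref{down}, the segment $[x^{j+1},y^{j+1}]$ lies within $Cer_j$ of the approximate spine at $(x,j)$, and
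\[
|(I-\Pi_j)v_{j+1}|\le(C+C_1)\,e\,|v_{j+1}| .
\]
We have $v_j=Hv_{j+1}$, where $H$ is the average of $D\Phi_j$ on this segment. By \eqref{first} and \eqref{second}, $\|H-\Pi_j\|\le C\eps_j$ and $\|\Pi_jH\Pi_j-\Pi_j\|\le Ce^2$. Consequently
\[
|(I-\Pi_j)v_j|\le C\eps_j|v_{j+1}|,\qquad|\Pi_jv_j-\Pi_jv_{j+1}|\le C(1+C_1)\,e^2|v_{j+1}|,
\]
with $C$ independent of $C_1$. The Pythagorean theorem now gives
\begin{equation}\label{quadratic}
\big||v_j|-|v_{j+1}|\big|\le C(1+C_1)^2e^2|v_{j+1}| .
\end{equation}
Fix $C_1$ large and then $\delta$ small. Then $|v_{j+1}|\le2|v_j|$, and \eqref{tangent} holds for $j$.

Multiplying the estimates \eqref{quadratic} and using \eqref{budget}, we get $|v_a|=(1+O(\delta))|x-y|$. By \eqref{across}, all the projections $\Pi_a^x$, $x\in X$, lie within $C\delta$ of a fixed one, $\Pi_*$. So \eqref{tangent} gives $|\Pi_*v_a|=(1+O(\delta))|x-y|$. We identify the range of $\Pi_*$ with $\R^k$ and set $\iota(x)=\frac32\Pi_*x^a$.
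\end{proof}

\section{The Lipschitz Parametrization Theorem}\label{lip}

\begin{theorem}[Lipschitz parametrization]\label{lipthm}
Let $(E,S)$ be $(k,M)$-admissible. If $k=0$, then $\#S\le C(n,M)$. If $k\ge1$, then $S$ lies in the image of a $C(n,M)$-Lipschitz map $[0,1]^k\to\R^n$.
\end{theorem}

We construct the inverse of the parametrization on finite sets. Call $f\colon Z\to\R^k$ \textbf{expanding} if $|f(z)-f(z')|\ge|z-z'|$ for all $z,z'\in Z$. For finite $Z\subset\R^n$, let $\rad(Z)$ be the least radius of a closed ball which contains the image of an expanding map, with $\rad(\varnothing)=0$. If $Z=Z_1\cup\dots\cup Z_m$, then
\begin{equation}\label{pack}
\rad(Z)\le C(n)\,m^{1/k}\big(\max_i\rad(Z_i)+\diam Z\big).
\end{equation}
To see this, make the $Z_i$ disjoint and center their images at points of a cubic lattice of spacing $2\max_i\rad(Z_i)+\diam Z$. Packings of cubes were used to construct Lipschitz maps by Badger and Schul \cite{BS}.

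\begin{proof}[Proof of Theorem \ref{lipthm}]
Let $k\ge1$. We shall choose $p=p(n)$, and we take $\eta$ from Theorem \ref{chart}. Fix an integer $q$. Let $N(t)$ be the supremum of $\rad(Z)$ over all $(k,M)$-admissible pairs $(E,Z)$ with $\#Z\le q$ and $W_0\le t$ on $Z$. It is finite by \eqref{pack}, and $N(t)=0$ for $t<0$. We shall bound $N(M)$ independently of $q$.

Take such a pair. For $x\in Z$, let $j(x)$ be the first $j\ge0$ for which $(x,j)$ is thin. It exists because $Z$ is finite. Put $s_x=r_{j(x)}$. Select centers one at a time: choose an uncovered point $x$ for which $s_x$ is largest, let $Z_x$ be the set of uncovered points in $B(x,s_x)$, and declare these points covered. The sets $Z_x$ partition $Z$, and the set $X$ of centers satisfies
\begin{equation}\label{sep}
|x-x'|\ge\max\{s_x,s_{x'}\}\qquad\text{for }x\ne x' .
\end{equation}
If $B(x,r_j)$ contains another center, then $j<j(x)$, so $(x,j)$ is thick. Theorem \ref{chart} with $a=0$ provides a chart $\iota\colon X\to\R^k$.

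Fix $x\in X$ and $j=j(x)$. By thinness, $Z_x\cap Y_j$ is a union of at most $C(n)2^{p(k-1)}$ sets of diameter less than $r_{j+p}$. By rescaling, each has $\rad\le r_{j+p}N(t)$. The set $Z_x\setminus Y_j$ is a union of at most $C(n)2^{pn}$ sets of diameter less than $r_{j+p}$. On these $W_{j+p}\le t-\eta$, so each has $\rad\le r_{j+p}N(t-\eta)$. Applying \eqref{pack} to each family, and then to the union of the two, gives
\[
\rad(Z_x)\le Ks_x,\qquad K=C(n)2^{-p/k}N(t)+C(n,p)\big(N(t-\eta)+1\big).
\]

Choose expanding maps $f_x\colon Z_x\to\R^k$ with $|f_x|\le Ks_x$, and define
\[
f(z)=(2K+3)\,\iota(x)+f_x(z)\qquad\text{for }z\in Z_x .
\]
If $z\in Z_x$ and $z'\in Z_{x'}$ with $x\ne x'$, then \eqref{sep} gives $|f(z)-f(z')|\ge3|x-x'|\ge|z-z'|$. So $f$ is expanding. Its image lies in a ball of radius $5K+6$, and hence $N(t)\le5K+6$. Choose $p$ so that $5C(n)2^{-p/k}\le1/2$. Since $N(t)$ is finite, we obtain
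\[
N(t)\le C(n)\big(N(t-\eta)+1\big).
\]
After at most $M/\eta+1$ iterations, $N(M)\le C(n,M)$.

Now take an increasing sequence of finite subsets of $S$ with dense union. The inverses of their expanding maps are $1$-Lipschitz. By Kirszbraun's theorem they extend to $1$-Lipschitz maps on the closed ball of radius $C(n,M)$ in $\R^k$. A subsequence converges uniformly, and the image of the limit contains $S$. Composing with a Lipschitz map of $[0,1]^k$ onto this ball finishes the case $k\ge1$.

Let $k=0$. Estimate \eqref{small} used only the perimeter bound, so it remains valid. Suppose $x,y\in S$ and $r_{j+1}\le|x-y|<r_j$. The left side of \eqref{small} is at least $r_{j+1}/M$. Taking $s$ to be a small multiple of $r_j$ gives $d(y,64r_j)\ge c(n,M)$. Thus the distances from any point of $S$ to the others lie in at most $m=M/c^2$ of the intervals $[r_{j+1},r_j)$. A finite set with this property has at most $C(n)^m$ points, by induction on $m$. Indeed, split it into $C(n)$ parts, each with at most a quarter of its diameter. Within its part, every point loses the interval containing its largest distance. This bounds every finite subset of $S$.
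\end{proof}

\section{Decomposition into Bi-Lipschitz Curves}\label{curves}

The preceding construction can send nearby points far apart. When $k=1$ this can be avoided after a bounded number of subdivisions. Call $Z\subset\R^n$ \textbf{$N$-linear} if there is $f\colon Z\to\R$ with
\[
|z-z'|\le|f(z)-f(z')|\le N|z-z'|\qquad\text{for all }z,z'\in Z .
\]

\begin{theorem}[Bi-Lipschitz decomposition]\label{bilip}
If $(E,S)$ is $(1,M)$-admissible, then $S$ is covered by at most $N$ compact $N$-linear sets, where $N=N(n,M)$.
\end{theorem}

In this section $p=10$, and $\eta$ is given by Theorem \ref{chart}. We call a finite set $X\subset S$ \textbf{sparse} if the following holds: whenever $x,x'\in X$ are distinct, $j\ge0$ and $|x-x'|<100r_j$, at least one of $x,x'$ is at distance less than $2^{-13}r_j$ from $Y_j$. Subsets of sparse sets are sparse.

\begin{lemma}[Sparse sets]\label{sparse}
Every sparse set $X$ is $5$-linear.
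\end{lemma}

\begin{proof}
We argue by induction on $\#X$, and assume $\#X\ge2$. A \textbf{cluster} is a nonempty proper subset $P\subset X$ with
\[
\diam P\le\tfrac1{20}\dist(P,X\setminus P).
\]
Singletons are clusters. Two clusters $P,P'$ which meet are nested. Otherwise there would be $u\in P\cap P'$, $v\in P\setminus P'$ and $v'\in P'\setminus P$, with $400|u-v|\le20|u-v'|\le|u-v|$. So the maximal clusters partition $X$. Choose a point $x_P$ in each maximal cluster $P$, and let $R$ be the set of chosen points.

We claim that $R$ is $2$-linear. This is clear if $\#R=2$, so let $\#R\ge3$. Let $r_{a+1}\le\diam X<r_a$. By Theorem \ref{chart}, it suffices to show that $(x,j)$ is thick whenever $x,x'\in R$ are distinct, $j\ge a$ and $|x-x'|<r:=r_j$. Note that $\diam X\ge r/2$, and that no cluster contains both $x$ and $x'$.

We first show that $X\cap B(x,42r)$ contains three points at mutual distances greater than $r/200$. Let $P_1$ be the set of its points within distance $r/200$ of $x$, and let $P_2$ be the rest. If there are no three such points, then $P_1$ and $P_2$ have diameter at most $r/100$. If $P_2\cap B(x,r)=\varnothing$, then $P_1$ is a cluster containing $x$ and $x'$, which is impossible. Otherwise $P_1\cup P_2$ has diameter at most $2r$ and is at distance at least $40r$ from the rest of $X$. It contains $x$ and $x'$, so it must be all of $X$. But then $\dist(P_1,P_2)\ge r/2-r/50>r/5$. Thus $P_1$ and $P_2$ are clusters, contrary to $\#R\ge3$.

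By sparseness, at least two of the three points are at distance less than $2^{-13}r$ from $Y_j$. Hence $Y_j\cap B(x,50r)$ contains two points at distance greater than $r/200-2^{-12}r>2r_{j+p}$. So $(x,j)$ is thick, and the claim follows.

Let $\iota\colon R\to\R$ be the resulting map. By induction each maximal cluster $P$ is $5$-linear, by means of a map $f_P$ which we normalize by $f_P(x_P)=0$. Put $f=2\iota(x_P)+f_P$ on $P$. Let $z\in P$ and $z'\in P'\ne P$, and put $D=|x_P-x_{P'}|$. Both clusters have diameter at most $D/20$, so
\[
\tfrac9{10}D\le|z-z'|\le\tfrac{11}{10}D,\qquad\tfrac32D\le|f(z)-f(z')|\le\tfrac92D .
\]
Thus $X$ is $5$-linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilip}]
It is enough to treat finite $S$. In general we then exhaust a countable dense subset by finite sets, make the partitions and the maps converge by a diagonal argument, and take closures.

We prove the following statement: there is $N_t=N_t(n,M)\ge1$ such that, for every $(1,M)$-admissible pair with $S$ finite and $W_0\le t$ on $S$, the set $S$ is a union of at most $N_t$ sets which are $N_t$-linear. This is vacuous for $t<0$. It suffices to deduce it for $t$ from the statement for $t-\eta$. Write $N=N_{t-\eta}$, and assume $\#S\ge2$.

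Let $h$ be the least distance between distinct points of $S$. Define
\[
\rho_0(z)=\inf\{|z-y|+r_j: j\ge0,\ y\in Y_j\},\qquad\rho=\max\{h,\min\{1,\rho_0\}\},
\]
with $\inf\varnothing=\infty$. The function $\rho$ is $1$-Lipschitz. Let $X\subset S$ be maximal subject to $|x-x'|\ge\frac1{10}\max\{\rho(x),\rho(x')\}$ for distinct $x,x'$. By maximality we can partition $S$ into sets $S_x\subset B(x,\rho(x)/9)$, $x\in X$.

Each $S_x$ is a union of at most $C(n)N$ sets which are $N$-linear. To see this we may assume $\#S_x\ge2$, so that $h<2\rho(x)/9$. Choose $j$ with $\rho(x)/4<r_j\le\rho(x)/2$. Every $z\in S_x$ has $\rho(z)>\frac89\rho(x)>h$. Hence $\rho_0(z)\ge\rho(z)>r_j$, and $z\notin Y_j$. Thus $W_{j+p}\le t-\eta$ on $S_x$. Now split $S_x$ into $C(n)$ sets of diameter less than $r_{j+p}$, rescale, and apply the inductive hypothesis. We denote the resulting pieces by $S_{x,i}$, $1\le i\le C(n)N$, allowing empty ones.

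Join distinct $x,x'\in X$ by an edge if $|x-x'|<2^{20}\min\{\rho(x),\rho(x')\}$. Joined points have comparable values of $\rho$, so this graph has degree at most $C(n)$. Hence $X$ splits into $C(n)$ classes, none of which contains an edge. Fix one class $X'$.

The set $X'$ is sparse. Indeed, if two of its points satisfy $|x-x'|<100r_j$, then $\rho<2^{-13}r_j$ at one of them. At that point $\rho_0<2^{-13}r_j$ as well, and the sets $Y_i$ decrease. Let $\iota\colon X'\to\R$ be given by Lemma \ref{sparse}.

Fix $i$. For $x\in X'$, let $f_x$ be a map showing that $S_{x,i}$ is $N$-linear, translated so that $|f_x|\le\frac29N\rho(x)$. Put $f=3N\iota(x)+f_x$ on $S_{x,i}$. Let $x,x'\in X'$ be distinct and $D=|x-x'|$. As they are not joined and $\rho$ is $1$-Lipschitz, $\rho(x)$ and $\rho(x')$ are at most $2D$. For $z\in S_{x,i}$ and $z'\in S_{x',i}$ we conclude that
\[
\tfrac12D\le|z-z'|\le\tfrac32D,\qquad2ND\le|f(z)-f(z')|\le16ND .
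\]
So $\bigcup_{x\in X'}S_{x,i}$ is $32N$-linear. At most $C(n)N$ such sets cover $S$, which completes the induction.
\end{proof}

\section{Analysis of the Singular Set}\label{analysis}

\begin{proof}[Proof of Theorem \ref{main}]
Closedness and (i) are in Lemma \ref{blowups}. Let $n\ge8$. We have $R_x\ge r$ on $B(x_0,r)$. Split $\Sigma\cap B(x_0,r)$ into boundedly many sets of diameter less than $\vartheta r/128$, and dilate by $128/(\vartheta r)$. Since $d(x,s)^2\le C\int_s^{2s}d(x,t)^2\,dt/t$, Proposition \ref{input} and \eqref{upper} show that each piece gives an $(n-8,M)$-admissible pair, with $M=M(n,\lambda,\Lambda,\omega,R_0)$.

Theorem \ref{lipthm} gives (ii). For $n\ge9$ it gives boundedly many Lipschitz maps, with images in $B(x_0,Cr)$. We place their domains in subcubes of $[0,r]^{n-8}$ whose sizes and mutual distances are comparable to $r$, and extend by Kirszbraun's theorem. This proves (iii). Finally, (iv) follows from Theorem \ref{bilip} and (K3).
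\end{proof}

\begin{proof}[Proof of Corollary \ref{mink}]
The case $n=8$ is immediate. For $n\ge9$, the set $\Sigma\cap B(x_0,r)$ is covered by $C(r/s)^{n-8}$ balls of radius $s$, which gives the upper bound. A compact $K\subset\Sigma$ lies in finitely many Lipschitz images of cubes, and hence in one. So (K2) applies, and $\pi^4/24$ is the volume of the unit ball of $\R^8$.
\end{proof}

The same argument removes the exceptional null set from every stratum.

\begin{corollary}[Singular strata]
Let $E$ be as in Theorem \ref{main} and $1\le k\le n-1$. The set of points of $U\cap\partial E$ at which no blow-up is invariant along a $(k+1)$-dimensional subspace is contained in countably many Lipschitz images of $[0,1]^k$.
\end{corollary}

\begin{proof}
At such a point $\liminf_{r\to0}\sigma_{k+1}(x,r)>0$. Otherwise some blow-up would be invariant along a $(k+1)$-dimensional subspace in $B_1$, and hence everywhere, as it is a cone. So the stratum is covered by the sets
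\[
\{x\in U:R_x\ge1/i,\ \sigma_{k+1}(x,r)\ge1/i\text{ for all }r\le1/i\},\qquad i=1,2,\dots
\]
Each is a countable union of sets which give admissible pairs after dilation, and Theorem \ref{lipthm} applies.
\end{proof}

\section{Sharpness of the Dini Condition}\label{examples}

To prove Theorem \ref{sharp}, we bend the cylinder over Simons' cone along the graph of a lacunary series. We then choose a weight for which the bent set is minimizing. Throughout, $\tau>0$ is a small parameter, and constants do not depend on it.

\subsection{The singular set}

Put $\bar\omega=\min\{\omega/\omega(1),1\}$ and $\eps(r)=\sqrt{\bar\omega(r^2)}$. By concavity, $\eps$ is nondecreasing, $\eps(r)/r$ is nonincreasing, and $\min\{r,1\}\le\eps(r)\le1$. In particular $\eps$ is locally Lipschitz on $(0,\infty)$, and
\begin{equation}\label{epsprop}
0\le\eps'(r)\le\eps(r)/r,\qquad\eps(r)^2\le\bar\omega(r\eps(r)).
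\end{equation}
For $j\ge1$ let $\beta_j=\eps(r_j)-\frac12\eps(r_{j-1})$. Then $0\le\beta_j\le\eps(r_j)$ and
\begin{equation}\label{tele}
\eps(r_j)=2^{-j}+\sum_{i=1}^j2^{i-j}\beta_i .
\end{equation}
Let $q\in\{1,2\}$. If $\sum\beta_j^q<\infty$, then Young's inequality gives $\sum\eps(r_j)^q<\infty$, that is, $\int_0^1\omega^{q/2}\,dr/r<\infty$. Therefore
\begin{equation}\label{diverge}
\sum\beta_j=\infty,\qquad\text{and}\qquad\sum\beta_j^2=\infty\ \text{ if $\omega$ is not Dini}.
\end{equation}
Define
\[
f(t)=\tau\sum_{j\ge1}\beta_j2^{-j}\sin(2^jt),\qquad m(t,r)=\tau\sum_{j\ge1,\ r_j\ge r}\beta_j\cos(2^jt).
\]
By \eqref{tele} we have $\sum_{r_j\ge r}2^j\beta_j\le\eps(r)/r$, and also $\sum_{r_j<r}2^{-j}\beta_j\le2r\eps(r)$. Hence, if $K\ge1$, $|t-t'|\le Kr$ and $r/K\le r'\le Kr$, then
\begin{equation}\label{flat}
r^{-1}|f(t')-f(t)-m(t,r)(t'-t)|+|m(t',r')-m(t,r)|\le C_K\tau\eps(r).
\end{equation}
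Write $z=(t,s,\xi,y)\in\R\times\R\times\R^7\times\R^{n-9}$. The singular set will be
\[
\Gamma=\{z:s=f(t),\ \xi=0\}.
\]

\begin{lemma}[Irregularity of $\Gamma$]\label{gamma}
The set $\Gamma$ has properties (i) and (ii) of Theorem \ref{sharp}.
\end{lemma}

\begin{proof}
(i) Let $l\ge1$. By \eqref{diverge}, as $r\to0$ we have $m(t,r)\to+\infty$ for $t\in2\pi2^{-l}\mathbb Z$, and $m(t,r)\to-\infty$ for $t\in2\pi2^{-l}(\mathbb Z+\frac13)$. By \eqref{flat} and continuity, the difference quotients of $f$ take every real value on every interval. So the chords of any nonempty relatively open part of $\Gamma$ have directions dense among those of $\{\xi=0\}$, a space of dimension $n-7$. Such a part cannot lie in a Lipschitz graph over an $(n-8)$-plane, since the projection onto that plane would be injective on $\{\xi=0\}$. Baire's theorem gives (i).

(ii) Suppose that $\Gamma\cap B$ is covered, up to an $\cH^{n-8}$-null set, by countably many $C^1$ submanifolds of dimension $n-8$. The projection $z\mapsto(t,y)$ maps $\Gamma\cap B$ onto an open set. The null set and the critical points of the projection on these submanifolds have images of measure zero. Near the other points the submanifolds are $C^1$ graphs. By Fubini's theorem, $f$ therefore agrees with a $C^1$ function $g$ on a set $Z\subset\R$ of positive measure.

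Let $t\in Z$ be a density point. For all small $r$ there is $t'\in Z$ with $r/2\le|t'-t|\le r$. Then \eqref{flat} gives $m(t,r)\to g'(t)$. By (K4), $\sum\beta_j^2<\infty$, contrary to \eqref{diverge}.

If $\cH^{n-8}(\Gamma\cap B)$ were finite, then slicing in $y$ \cite[2.10.25]{Fed} would give an arc of the graph of $f$ of finite length. Then $\Gamma$ would be rectifiable in a smaller ball meeting it, which we have just excluded.
\end{proof}

\subsection{Normal coordinates}

For $q\in\Gamma$ with first coordinate $t_q$, and $m=m(t_q,r)$, define an affine map $\ell_{q,r}\colon\R^n\to\R^8$ by
\[
\ell_{q,r}(z)=\Big(\frac{s-f(t_q)-m(t-t_q)}{\sqrt{1+m^2}},\ \xi\Big).
\]
Its differential has orthonormal rows, so $|\ell_{q,r}|$ is the distance to its zero set. By \eqref{flat}, each of its zeros in $B(q,Kr)$ lies within $C_K\tau\eps(r)r$ of $\Gamma$. Also, for $q'\in\Gamma\cap B(q,Kr)$ and $r/K\le r'\le Kr$,
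\begin{equation}\label{coherent}
r^{-1}|\ell_{q,r}(q')|+\|D\ell_{q,r}-D\ell_{q',r'}\|\le C_K\tau\eps(r).
\end{equation}

Take a Whitney decomposition of $\R^n\setminus\Gamma$ with its usual partition of unity $\{\varphi_Q\}$. Let $q_Q\in\Gamma$ be a point nearest to the cube $Q$. Put $\Psi=\sum_Q\varphi_Q\,\ell_{q_Q,\diam Q}$ outside $\Gamma$, and $\Psi=0$ on $\Gamma$. By \eqref{coherent}, at each $z\in B(q,Kr)$ with $\dist(z,\Gamma)\ge r/K$ we have
\begin{equation}\label{Psi}
r^{-1}|\Psi-\ell_{q,r}|+\|D\Psi-D\ell_{q,r}\|+r\|D^2\Psi\|\le C_K\tau\eps(r).
\end{equation}
Apply this with $r=\dist(z,\Gamma)$ and $q$ a nearest point to $z$. In that case $(1-C\tau)r\le|\ell_{q,r}(z)|\le r$. So for small $\tau$ the function $\rho=|\Psi|$ lies between $r/2$ and $2r$, and $\Psi$ is $2$-Lipschitz. With $e=\tau\eps(\rho)$, we have almost everywhere
\begin{equation}\label{submersion}
\|D\Psi D\Psi^t-I\|+\rho\|D^2\Psi\|\le Ce,\qquad|\nabla e|\le2e/\rho,\qquad\rho\ge|\xi|/2 .
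\end{equation}

\subsection{Calibration}

We use a sub-calibration of Simons' cone, following De Philippis and Paolini \cite{DP}. The homogeneity $7/2$, which makes it strict, appears in work of De Philippis and Maggi \cite{DM}.

For $w=(w',w'')\in\R^4\times\R^4$ with $w\ne0$, let $u(w)=(|w'|^2-|w''|^2)/|w|^2$. Then $|\nabla u|^2=4(1-u^2)/|w|^2$ and $\Delta u=-16u/|w|^2$. The normalized gradient of $|w|^{7/2}u$ is
\[
V_0=\frac1N\Big(\frac72\,u\,\frac w{|w|}+|w|\nabla u\Big),\qquad N=\Big(4+\frac{33}4u^2\Big)^{1/2}\le\frac72,
\]
and a direct computation gives
\begin{equation}\label{V0}
\divr V_0=\frac{u\,(1+\frac{825}8u^2)}{|w|N^3},\qquad V_0\cdot\nabla u=\frac{4(1-u^2)}{|w|N}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
On $\R^n\setminus\Gamma$ define
\[
\phi=u\circ\Psi,\qquad V=\frac{D\Psi^t\,V_0(\Psi)}{|D\Psi^t\,V_0(\Psi)|},\qquad E=\{\phi<0\}.
\]
Outside $\Gamma$, the boundary $\partial E$ is a smooth hypersurface with outer normal $V$.

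By \eqref{submersion}, the denominator of $V$ is $1+O(e)$ and has gradient $O(e/\rho)$. The numerator has divergence $(\divr V_0)(\Psi)+O(e/\rho)$. Hence \eqref{V0} gives, for small $\tau$ and a constant $C_1$,
\[
\sgn(\phi)\divr V\ge\frac{|\phi|}{43\rho}-C_1\frac e\rho,\qquad V\cdot\nabla\phi\ge\frac1\rho\quad\text{on }\{|\phi|\le1/2\}.
\]
We correct the sign of the divergence near $\partial E$ by the factor
\[
b=\exp\big(2C_1e\min\{|\phi|,\,86C_1e\}\big).
\]
We may assume $86C_1e\le1/2$. Where $|\phi|<86C_1e$, we have $\sgn(\phi)V\cdot\nabla\log b\ge(2C_1e-Ce^2)/\rho$ almost everywhere. Elsewhere $|\phi|/43\ge2C_1e$, and $|\nabla\log b|\le Ce^2/\rho$ almost everywhere. In both cases, for small $\tau$,
\begin{equation}\label{sign}
\sgn(\phi)\divr(bV)\ge b\,\frac{C_1e-Ce^2}\rho\ge0 .
\end{equation}

The field $bV$ is bounded, and it is locally Lipschitz outside $\Gamma$. Its derivative is bounded by the locally integrable function $C/|\xi|$. The set $\{\xi=0\}$ is $\cH^{n-1}$-null, and it can be removed by cutoffs whose gradients tend to zero in $L^1_{\mathrm{loc}}$. With these cutoffs, the divergence theorem on $E$ shows that $\partial E$ has locally finite $\cH^{n-1}$-measure, since $bV\cdot\nu_E=1$ on $\partial E\setminus\Gamma$. So $E$ has locally finite perimeter. The same cutoffs justify the Gauss--Green formula for $bV$. If $B$ is a ball and $F\Delta E\Subset B$, then \eqref{sign} gives
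\begin{equation}\label{calib}
\int_{B\cap\partial^*F}b\,d\cH^{n-1}-P(E;B)\ge\int(1_F-1_E)\divr(bV)\ge0 .
\end{equation}

Let $D=\dist(\cdot,\partial E)$. The function $\rho\phi$, extended by zero on $\Gamma$, is Lipschitz and vanishes on $\partial E$. Thus $|\phi|\le CD/\rho$. By \eqref{epsprop} and the concavity and monotonicity of $\bar\omega$,
\[
b-1\le C\tau\,\eps(\rho)^2\min\Big\{\frac D{\rho\,\eps(\rho)},1\Big\}\le C_2\tau\,\bar\omega(D).
\]
Set $a=1+C_2\tau\bar\omega(D)$. Then $a\ge b$, and $a=1$ on $\partial E$. By \eqref{calib}, $E$ minimizes $\cF_A$ for $A=a^2I$. For small $\tau$ we have $a\le2$, and \eqref{coeff} holds because $\bar\omega$ is subadditive.

It remains to identify the singular set. Let $q\in\Gamma$ and $s_h\to0^+$. Along a subsequence, $D\ell_{q,s_h}$ converges to a linear map $\ell$ with orthonormal rows. Suppose $\ell(z)\ne0$. Since $\eps(s_h)\to0$, estimate \eqref{coherent} shows that $\dist(q+s_hz,\Gamma)/s_h$ is bounded below for large $h$. Then \eqref{Psi} gives $\Psi(q+s_hz)/s_h\to\ell(z)$. Thus every blow-up of $E$ at $q$ has the form $\{u\circ\ell<0\}$, a cylinder over the region bounded by Simons' cone. It follows that $\partial E=\overline{\partial^*E}$ and $\Sigma(E;\R^n)=\Gamma$. Lemma \ref{gamma} completes the proof.
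\end{proof}

\appendix

\section{The Exponent at Regular Points}\label{app}

\begin{proposition}[$C^{1,\alpha/2}$-regularity]
If $\omega(r)=\kappa r^\alpha$ with $0<\alpha<1$ in Theorem \ref{main}, then $U\cap\partial^*E$ is a $C^{1,\alpha/2}$-hypersurface.
\end{proposition}

\begin{proof}
This is the usual Campanato argument. By \cite{Simmons}, $E$ is locally the subgraph of a function $u\in C^{1,\alpha/4}$. Let $D_r\subset\R^{n-1}$ be a small disk centered at $y_0$. Let $\zeta_0$ be the mean of $\nabla u$ on $D_r$, and put $\varphi(r)=\int_{D_r}|\nabla u-\zeta_0|^2$. The function
\[
g(\zeta)=\big\langle A(y_0,u(y_0))(-\zeta,1),(-\zeta,1)\big\rangle^{1/2}
\]
is smooth, and the quadratic form $Q=\frac12D^2g(\zeta_0)$ is positive definite, locally uniformly in $y_0$ and $r$.

Let $v$ minimize $\int_{D_r}Q(\nabla v-\zeta_0)$ subject to $v=u$ on $\partial D_r$. The global $C^{1,\alpha/4}$ Schauder estimate gives $|\nabla u-\zeta_0|+|\nabla v-\zeta_0|\le Cr^{\alpha/4}$. By \eqref{coeff} and \eqref{almost},
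\[
\int_{D_r}g(\nabla u)\le\int_{D_r}g(\nabla v)+Cr^{n-1+\alpha}.
\]
Expand $g$ at $\zeta_0$. The linear terms cancel, and we get
\[
\int_{D_r}Q(\nabla u-\nabla v)=\int_{D_r}\big(Q(\nabla u-\zeta_0)-Q(\nabla v-\zeta_0)\big)\le Cr^{\alpha/4}\varphi(r)+Cr^{n-1+\alpha}.
\]
Interior estimates for $v$ now give, for $s\le r$,
\[
\varphi(s)\le C\big((s/r)^{n+1}+r^{\alpha/4}\big)\varphi(r)+Cr^{n-1+\alpha}.
\]
The standard iteration yields $\varphi(s)\le Cs^{n-1+\alpha}$, locally uniformly in $y_0$. By Campanato's criterion, $\nabla u\in C^{0,\alpha/2}$.
\end{proof}

\end{document}
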